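\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\x}{\bs{x}}
\newcommand{\y}{\bs{y}}
\newcommand{\z}{\bs{z}}
\newcommand{\uu}{\bs{u}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\var}{var}

\title{Aging and species turnover in large random Lotka-Volterra systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

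\begin{abstract}
Consider a Lotka-Volterra system of $n$ species whose interactions are independent random variables with mean $-\mu/n$ and variance $\sigma^2/n$. Physicists predict that for $\sigma>\sqrt2$ the community never settles, but \emph{ages}: it keeps changing, on a time scale proportional to the time already elapsed. We prove this prediction in the limit $n\to\infty$ followed by $T\to\infty$, for every $\sigma>\sqrt2$ and every $\mu$ above an explicit bound which vanishes as $\sigma\downarrow\sqrt2$.

At age $T$, the abundances are asymptotically frozen over lags $o(T)$, on average over time. Yet in every window $[T,(1+\delta)T]$ a positive proportion of the species recovers from abundance $e^{-cT}$ to abundance of order one, and even the time averages fail to converge. At most times, the proportion of species that are not exponentially rare obeys May's bound $1/\sigma^2$. The entries only need a finite fourth moment.
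\end{abstract}

\maketitle

\section{Introduction}

Let $A_n=(A_{k\ell})$ be an $n\times n$ matrix whose entries are independent, with a fixed law of mean zero, variance one and finite fourth moment. We study the long-time behavior of the Lotka-Volterra (LV) system
\begin{equation}\label{eq:LV}
\frac{dx_k}{dt}=x_k\Bigg(1-x_k-\frac{\mu}{n}\sum_{\ell\in[n]}x_\ell+\frac{\sigma}{\sqrt n}\sum_{\ell\in[n]}A_{k\ell}x_\ell\Bigg),\qquad k\in[n]=\{1,\dots,n\}.
\end{equation}
The vector $\x_n=(x_k)$ collects the abundances of the species, $\mu$ measures the mean competition and $\sigma>0$ the heterogeneity of the interactions. The initial abundances are deterministic. They lie in a fixed compact subset of $(0,\infty)$, and their empirical measure converges to a law $\nu$.

Since May \cite{may}, a central question has been what happens to a large community when its interactions become strong. Mathematical work has concentrated on regimes where an equilibrium is reached. For Gaussian entries, $\mu=0$ and $\sigma\to0$, Bizeul and Najim \cite{bn} showed that a stable equilibrium containing all the species appears at the threshold $\sigma\sim(2\log n)^{-1/2}$. For fixed $\sigma$ some species vanish, and Clenet, Massol and Najim \cite{cmn} obtained a globally stable equilibrium for $\sigma<1/\sqrt2$. Under stability conditions of the same kind, the statistics of the equilibrium were computed for several matrix models in \cite{ahmn,hachem,ghn}; see also the survey \cite{survey}.

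Following Opper and Diederich \cite{od}, Bunin \cite{bunin} and Galla \cite{galla} predicted that the equilibrium phase ends at $\sigma=\sqrt2$. Beyond this value, physics computations find exponentially many unstable equilibria \cite{ros,lsr}, and simulations show fluctuations that become slower and slower \cite{roy,paf}. The work closest to ours is that of Arnoulx de Pirey and Bunin \cite{pb1,pb2}, who explained this slowdown. Species fall to exponentially small abundances, and the time they need to come back is comparable to the age of the system. Their analysis is not rigorous: it starts from a mean-field equation, assumes a scaling limit, and solves the limiting equations numerically. To our knowledge, no published proof of this picture exists. In this article we prove its main qualitative features.

Competition must be strong enough to keep the total biomass bounded. Let
\begin{equation}\label{eq:mu0}
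\mu_0(\sigma)=\sup\Big\{\sigma\,(\E u^2)^{1/2}\,\E[uZ]-\E u^2\Big\},
\end{equation}
where the supremum is over pairs of random variables with $Z\sim\mathcal N(0,1)$, $u\ge0$, $\E u=1$ and $\E u^2<\infty$. This number is finite, and $\mu_0(\sigma)\le C(\sigma-\sqrt2)$ for $\sqrt2\le\sigma\le2$ (see Section \ref{sec:prep}). We first identify the trajectory of a typical species.

\begin{theo}[Mean-field limit]\label{th:mf}
Let $\mu>\mu_0(\sigma)$. There is a positive continuous process $(x(t))_{t\ge0}$, whose law depends only on $(\sigma,\mu,\nu)$, with the following property. For every $T$, the solution of \eqref{eq:LV} is defined on $[0,T]$ with probability tending to one, and
$$
\frac1n\sum_{k\in[n]}\delta_{x_k(\cdot)}\xrightarrow[n\to\infty]{}\mathrm{Law}(x),\qquad \sup_{t\le T}\Big|\frac1n\sum_{k\in[n]}x_k(t)-\E x(t)\Big|\xrightarrow[n\to\infty]{}0
$$
in probability, the first convergence being weak convergence of measures on $C([0,T])$. Moreover
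$$
\dot x=x\,(1-x-\mu\,\E x+\sigma\xi),
$$
where $\xi$ is a centered Gaussian process, independent of $x(0)$, with $\E\,\xi(s)\xi(t)=\E\,x(s)x(t)$.
\end{theo}

Probabilities for $x$ are thus limiting proportions of species, and $\E|x(t)-x(s)|$ is the limit of $n^{-1}\sum_k|x_k(t)-x_k(s)|$. Our main result is the following.

\begin{theo}[Aging]\label{th:aging}
Let $\sigma>\sqrt2$ and $\mu>\mu_0(\sigma)$. Let $\delta>0$, and let $u_T\ge0$ satisfy $u_T=o(T)$.
\begin{enumerate}
\item \emph{(Slowing down.)}
$$
\frac1T\int_0^T\E\,|x(t+u_T)-x(t)|\,dt\xrightarrow[T\to\infty]{}0.
$$
\item \emph{(Turnover.)} There is $c>0$ such that, for every large $T$, there exist times $T\le s<t\le(1+\delta)T$ with
$$
\PP\big\{x(s)<e^{-cT},\ x(t)>c\big\}>c.
$$
\item \emph{(Time averages do not converge.)} With $\bar x(t)=t^{-1}\int_0^tx$,
$$
\liminf_{T\to\infty}\ \max_{T\le t\le(1+\delta)T}\E\,|\bar x(t)-\bar x(T)|>0.
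$$
\item \emph{(May's bound.)}
$$
\frac1T\int_0^T\Big(\PP\{x(t)\ge e^{-u_T}\}-\frac1{\sigma^2}\Big)_+dt\xrightarrow[T\to\infty]{}0.
$$
\end{enumerate}
\end{theo}

Statements (1)--(3) say that the time scale on which the community changes is its age. The proof analyzes all possible scaling limits of the dynamics. It assumes neither their uniqueness nor any form of stationarity.

\begin{rem}
Apply (2) with $\delta=1$ and $T=2^j$. With probability at least $c$, infinitely many of the resulting events occur, and then
$$
\limsup_{t\to\infty}x(t)\ge c\qquad\text{and}\qquad\liminf_{t\to\infty}t^{-1}\log x(t)\le-c/2.
$$
A positive proportion of the species therefore crashes and recovers infinitely often.
\end{rem}

\begin{rem}
May's criterion asks that a community of $\phi n$ species satisfy $\sigma^2\phi\le1$. Statement (4) shows that the dynamics enforces this criterion although no equilibrium is reached. The formal equilibrium of the mean-field equation violates it when $\sigma>\sqrt2$, see \eqref{eq:phi}. So the dynamics sustains strictly fewer abundant species than the static computation gives.
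\end{rem}

\begin{rem}
For each $\mu>0$, Theorem \ref{th:aging} covers an interval of values of $\sigma$ starting at $\sqrt2$. For each $\sigma>\sqrt2$, it covers all large $\mu$. For the \emph{relative} abundances, in a suitable clock, no condition on $\mu$ is needed (Section \ref{sec:remarks}).
\end{rem}

Slowing down and non-convergent time averages are classical in low dimension, near attracting heteroclinic cycles \cite{ml,gaun}. In high dimension, aging has been proved for the Langevin dynamics of the spherical Sherrington-Kirkpatrick model \cite{bdg}, using its energy function and the spectrum of its matrix. System \eqref{eq:LV} has no energy function. Mean-field limits like Theorem \ref{th:mf} are familiar for spin dynamics \cite{bg}; we give a proof because the vector field here is not globally Lipschitz.

\subsection*{Organization of the paper}
Section \ref{sec:mf} contains the proof of Theorem \ref{th:mf}, and Section \ref{sec:aging} that of Theorem \ref{th:aging}. Of Section \ref{sec:mf}, the latter uses only Sections \ref{sec:prep} and \ref{sec:limit}. Section \ref{sec:remarks} treats the replicator equation and lists what remains open.

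\section{Mean-field limit: proof of Theorem \ref{th:mf}}\label{sec:mf}

For $\uu\in\R^n$ we write $\la\uu\ra=n^{-1}\sum_ku_k$ and $\|\uu\|=\la\uu^2\ra^{1/2}$, and $|\uu|_2$ is the Euclidean norm. Operations on vectors are componentwise, and matrices carry the spectral norm. For a random variable, $\|u\|_p$ is the $L^p$ norm and $\|u\|=\|u\|_2$. Gaussian variables may be non-centered or degenerate.

\subsection{Some preparation}\label{sec:prep}

Put $B=n^{-1/2}A_n$. A classical change of time \cite{hs} separates the composition of the community from its biomass. Let $(\y_n,m_n)$ solve
\begin{equation}\label{eq:rep}
\dot\y_n=\y_n(\sigma B\y_n-\y_n-\lambda_n),\qquad \lambda_n=\la\y_n(\sigma B\y_n-\y_n)\ra,\qquad \dot m_n=1-(\mu-\lambda_n)m_n,
\end{equation}
with $m_n(0)=\la\x_n(0)\ra$ and $\y_n(0)=\x_n(0)/m_n(0)$. This solution is global and positive, and $\la\y_n\ra=1$. Direct differentiation shows that
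\begin{equation}\label{eq:clockn}
\x_n(\Theta_n(s))=m_n(s)\y_n(s),\qquad\text{where}\quad\Theta_n(s)=\int_0^s\frac1{m_n}.
\end{equation}
We work in the clock of \eqref{eq:rep} and return to that of \eqref{eq:LV} at the end of each proof. Fix $\kappa$ such that all the coordinates of $\y_n(0)$ lie in $[\kappa^{-1},\kappa]$.

Given a locally integrable function $h$, let $H(t)=\int_0^th$. The solution $y=\cY[h]$ of $\dot y=y(h-y)$, $y(0)=y_0\in[\kappa^{-1},\kappa]$, is given by
\begin{equation}\label{eq:logistic}
y(t)=y_0\,e^{H(t)-X(t)},\qquad X(t):=\int_0^ty=\log\Big(1+y_0\int_0^te^{H(s)}ds\Big).
\end{equation}
In particular,
\begin{equation}\label{eq:lip}
\cY[h](t)\le\kappa e^{H(t)},\qquad \big|\log\cY[h](t)-\log\cY[\tilde h](t)\big|\le2\int_0^t|h-\tilde h|.
\end{equation}
Suppose that $h$ and $\tilde h$ are random, each bounded above by a Gaussian process $g$ with $\int_0^t\|g\|\le R$. Then \eqref{eq:lip} and H\"older's inequality give
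\begin{equation}\label{eq:lip2}
\big\|\cY[h](t)-\cY[\tilde h](t)\big\|\le C_R\int_0^t\|h-\tilde h\|_4.
\end{equation}

We shall also use that, for $Z\sim\mathcal N(0,1)$ and any $w\in L^2$ with $\E|w|\le2$,
\begin{equation}\label{eq:basic}
\sigma\|w\|\,\E|wZ|\le\tfrac12\|w\|^2+C_\sigma.
\end{equation}
Indeed $\E|wZ|\le2a+\|w\|\,\|Z\un_{|Z|>a}\|$, and we can choose $a$ so that $\sigma\|Z\un_{|Z|>a}\|\le1/4$. Hence $\mu_0(\sigma)\le C_\sigma$, and the expression in \eqref{eq:mu0} is negative unless $\|u\|^2\le2C_\sigma$. It is also at most $(\sigma/\sqrt2-1)\|u\|^2$, since $\E[uZ]\le\|u\|\,\|Z_+\|$. This gives the bound on $\mu_0$ stated in the introduction.

\subsection{The limiting equation}\label{sec:limit}

Consider a probability space generated by a variable $y_0$ and an independent sequence of i.i.d.\ standard Gaussian variables. The law of $y_0$ is that of $x(0)/m(0)$, where $x(0)\sim\nu$ and $m(0)=\E x(0)$. The space $L^2$ is separable, so we can fix a linear isometry $U$ from $L^2$ into the closed span of the Gaussian sequence. This operator plays the role of $B$. The limit of \eqref{eq:rep} will be
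\begin{equation}\label{eq:mf}
y=\cY[h],\qquad h=\sigma Uy-\lambda,\qquad\lambda=\sigma\E[y\,Uy]-\|y\|^2.
\end{equation}

\begin{lemma}\label{lem:exist}
Equation \eqref{eq:mf} has a unique solution in $C(\R_+;L^2)$. It satisfies
$$
\E y(t)=1,\qquad\lambda(t)\le\mu_0,\qquad\int_0^T\|y\|^2\le C(1+T).
$$
\end{lemma}

\begin{proof}
The map $y\mapsto h$ takes Gaussian values, and it is Lipschitz from bounded subsets of $L^2$ to $L^4$. By \eqref{eq:lip2}, Picard iteration yields a unique maximal solution, which continues as long as $\|y\|$ stays bounded. Since $\frac d{dt}\E y=\lambda(1-\E y)$, we have $\E y=1$, hence $\lambda\le\mu_0$. By Jensen's inequality and \eqref{eq:logistic},
$$
0\ge\E\log y(T)=\E\log y_0-\int_0^T\lambda-T.
$$
As $-\lambda\ge\frac12\|y\|^2-C_\sigma$ by \eqref{eq:basic}, the integral bound follows. It gives $\int_0^T\|h\|\le C(1+T)$. By \eqref{eq:lip}, $\|y\|$ cannot blow up in finite time.
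\end{proof}

Let $m$ solve $\dot m=1-(\mu-\lambda)m$. If $\mu>\mu_0$, then $0<m\le m_+:=\max\{m(0),(\mu-\mu_0)^{-1}\}$. We can thus define the process $x$ on $\R_+$ by
\begin{equation}\label{eq:clock}
x(\Theta(s))=m(s)y(s),\qquad\Theta(s)=\int_0^s\frac1m.
\end{equation}
It solves the equation of Theorem \ref{th:mf}, with $\xi(\Theta(s))=m(s)Uy(s)$.

\subsection{Convergence}

By \eqref{eq:rep}, \eqref{eq:clockn} and \eqref{eq:clock}, Theorem \ref{th:mf} follows from the next proposition. Indeed, the proposition implies that $m_n\to m$ and $\Theta_n\to\Theta$ locally uniformly, in probability.

\begin{prop}\label{prop:conv}
For every $T$, in probability, $\lambda_n\to\lambda$ in $L^1([0,T])$, and the empirical measure of the coordinates of $\y_n$ converges weakly on $C([0,T])$ to the law of $y$.
\end{prop}

\begin{proof}
\emph{Step 1: norms.} For i.i.d.\ centered entries with variance $s^2$ and finite fourth moment, the norm of the matrix divided by $\sqrt n$ tends to $2s$ \cite[Chapter 5]{bs}. Hence $\|B\|\le3$ with probability tending to one. There is also $K_0$ such that, with probability tending to one,
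\begin{equation}\label{eq:sparse}
\sigma\|B_{JJ}\|\le1/4\quad\text{for all }J\subset[n]\text{ with }|J|\le n/K_0.
\end{equation}
To see this, split each entry into a bounded centered part and a centered part of small variance. The second part contributes at most $1/8$, by the result just quoted. For a given $J$, Hoeffding's inequality and a net show that the first part contributes more than $1/8$ with probability at most $2\cdot9^{2|J|}e^{-cn}$. A union bound concludes if $K_0$ is large.

\emph{Step 2: a discrete scheme.} Fix a large $K\ge\max(K_0,\kappa)$ and a mesh $\delta>0$, and let $t_j=j\delta$. Define recursively
$$
g(t)=\sigma Uz(t_j)-\lambda(t_j)\quad(t_j\le t<t_{j+1}),\qquad f=\min(g,K),\qquad z=\cY[f].
$$
Define $\bs g_n,\bs f_n,\z_n$ in the same way, with $B$ and $\y_n(0)$ in place of $U$ and $y_0$, and with the same deterministic function $\lambda$. Then $z$ and $\z_n$ take values in $(0,K]$.

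Below, $c$ and $C$ may depend on $T$, but not on $K$ except in Step 3. As long as $\|z-y\|\le1$, the Gaussian variables $g(t)$ are bounded in $L^2$, so $\|f-g\|_4\le Ce^{-cK^2}$. Also $\|g(t)-h(t)\|_4\le C\sup_{s\le t}\|z-y\|+o(1)$ as $\delta\to0$. By \eqref{eq:lip2} and Gronwall's lemma, if $\delta=\delta(K)$ is small enough, then
\begin{equation}\label{eq:scheme}
\sup_{t\le T}\big(\|z-y\|+\|f-h\|+\|f-g\|\big)\le\eps_K:=Ce^{-cK^2}.
\end{equation}

\emph{Step 3: the limit of the scheme.} Fix $K$ and $\delta$. We claim that the empirical measure of the coordinates of $(\y_n(0),(B\z_n(t_j))_{t_j\le T})$ converges in probability to the law of $(y_0,(Uz(t_j))_{t_j\le T})$, weakly and with second moments. We use the cavity method.

Fix $k\ne k'$. Run the scheme with the coordinates $k,k'$ of the vectors $\z_n(t_j)$ replaced by prescribed numbers in $[0,K]$. These numbers form a vector $a$, whose dimension does not depend on $n$. The output $\z^a$ is independent of the rows $k,k'$ of $B$, and $\z_n(t_j)=\z^a(t_j)$ for a random value of $a$. On the event that the other rows form a matrix of norm at most $3$, \eqref{eq:lip} gives by induction on $j$
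$$
|\z^a(t_j)-\z^{a'}(t_j)|_2\le C|a-a'|_2.
$$
On this event, $D(a)=\big(B(\z^a(t_j)-\z^0(t_j))\big)_k$ is therefore conditionally centered with variance $O(1/n)$, for each $a$. If $\|B\|\le3$, then $D$ is also $3C$-Lipschitz. A finite net shows that $\sup_a|D(a)|\to0$ in probability. Thus $(B\z_n(t_j))_k=(B\z^0(t_j))_k+o_P(1)$, and likewise for $k'$, uniformly in $k\neq k'$.

Suppose that the Gram matrix of $\z_n(t_0),\dots,\z_n(t_j)$ converges in probability to that of $z(t_0),\dots,z(t_j)$, as it does for $j=0$. Then the same holds for $\z^0$. Since $\z^0$ is bounded, Lindeberg's theorem shows that the coordinates $k$ and $k'$ of $(B\z_n(t_i))_{i\le j}$ converge in law to two independent copies of $(Uz(t_i))_{i\le j}$. A variance computation gives the weak convergence of the empirical measure up to index $j$. Each coordinate of $\z_n(t_{j+1})$ is a bounded continuous function of these variables and of the initial value, so the Gram matrices converge at step $j+1$. Finally, $D$ is bounded on $\{\|B\|\le3\}$ and $(B\z^0(t_j))_k$ has a bounded fourth moment. Hence second moments converge too.

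\emph{Step 4: comparison with the true solution.} Let $\bs r_n=\bs f_n-\sigma B\z_n+\lambda$. By Step 3 and \eqref{eq:scheme}, after decreasing $\delta$ if necessary,
$$
\sup_{t\le T}\big(\|\bs r_n\|+|\la\z_n\ra-1|\big)\le C\eps_K+o_P(1),\qquad\sup_{t\le T}\|\z_n\|\le C+o_P(1).
$$
Put $\uu=\y_n-\z_n$, and consider Volterra's entropy $\bs e=\uu-\z_n\log(\y_n/\z_n)\ge0$. We have
$$
\frac d{dt}\la\bs e\ra=\la(\bs f_n-\z_n)\bs e\ra+\sigma\la\uu\,B\uu\ra-\|\uu\|^2-\la\uu\,\bs r_n\ra-(\lambda_n-\lambda)(1-\la\z_n\ra).
$$
The set $J$ of coordinates where $\y_n>K$ has at most $n/K$ elements. Outside $J$ we have $\uu^2\le2K\bs e$. By \eqref{eq:sparse},
$$
\sigma\la\uu\,B\uu\ra\le\tfrac12\|\uu\|^2+C\|\uu\un_{J^c}\|^2\le\tfrac12\|\uu\|^2+CK\la\bs e\ra.
$$
Moreover $\bs f_n-\z_n\le K$ and $|\lambda_n-\lambda|\le C(1+\|\uu\|^2)$. With probability tending to one, it follows that
$$
\frac d{dt}\la\bs e\ra+\tfrac14\|\uu\|^2\le CK\la\bs e\ra+C\eps_K\quad\text{on }[0,T],\qquad\text{hence}\qquad\int_0^T\|\uu\|^2\le Ce^{CK}\eps_K.
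$$
The last bound tends to zero as $K\to\infty$.

Consequently $\lambda_n$ is close in $L^1([0,T])$ to $\la\z_n(\bs f_n+\lambda-\z_n)\ra$. This quantity converges to $\E[z(f+\lambda-z)]=\lambda+O(\eps_K)$, so $\lambda_n\to\lambda$. The growth rate $\sigma B\y_n-\lambda_n$ differs from $\bs f_n$ by $\sigma B\uu-(\lambda_n-\lambda)-\bs r_n$. By \eqref{eq:lip}, $\la\sup_{t\le T}|\log\y_n-\log\z_n|\ra$ is therefore small, and so is $\E\sup_{t\le T}|\log y-\log z|$. The empirical measure of the paths of $\z_n$ converges to the law of $z$ by Step 3. Letting $K\to\infty$ ends the proof.
\end{proof}

\section{Aging: proof of Theorem \ref{th:aging}}\label{sec:aging}

\subsection{Scaling limits and strategy of the proof}

For $T\ge1$, rescale the solution of \eqref{eq:mf} by setting
$$
y^T(t)=y(Tt),\qquad\eta^T(t)=Uy(Tt),\qquad\lambda^T(t)=\lambda(Tt).
$$
Let $X^T,\Xi^T,\Lambda^T$ be the primitives of these functions that vanish at $0$, and let $H^T=\sigma\Xi^T-\Lambda^T$. By \eqref{eq:logistic},
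\begin{equation}\label{eq:scaled}
X^T(t)=\frac1T\log\Big(1+y_0T\int_0^te^{TH^T(s)}ds\Big),\qquad\ell^T:=H^T-X^T=\frac1T\log\frac{y^T}{y_0}.
\end{equation}
From now on, letters without a superscript refer to limits as $T\to\infty$. The rescaling and the hard-wall dynamics that it leads to are taken from \cite{pb1,pb2}.

A \emph{reflected solution} consists of two processes $X(t)=\int_0^ty$ and $\Xi(t)=\int_0^t\eta$, with $y,\eta\in L^2_{\rm loc}(\R_+;L^2)$, and of a deterministic function $\Lambda(t)=\int_0^t\lambda$ with $\lambda\le\mu_0$, such that:
\begin{itemize}
\item $\Xi$ is a centered Gaussian process and $\E\,\Xi(s)\Xi(t)=\E X(s)X(t)$;
\item $\E X(t)=t$;
\item $X(t)=\max_{s\le t}H(s)$, where $H=\sigma\Xi-\Lambda$.
\end{itemize}
The map $X(t)\mapsto\Xi(t)$ extends to an isometry, again denoted by $U$, on the closed span $\cH$ of the variables $X(t)$. We write
$$
h=\sigma\eta-\lambda,\qquad\ell=H-X\le0,\qquad S(t)=\{\ell(t)=0\}.
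$$
The event $S(t)$ represents the species that are not exponentially rare.

Call $t>0$ \emph{regular} if $\Lambda'(t)=\lambda(t)$ and if $X,\Xi$ have derivatives $y(t),\eta(t)$ at $t$, both almost surely and in $L^2$. Almost every $t$ is regular. On $S(t)$ the path $\ell$ has a maximum at $t$, and off $S(t)$ the path $X$ is locally constant. Hence, at regular times,
\begin{equation}\label{eq:compl}
\eta(t)=Uy(t),\qquad\E y(t)=1,\qquad y(t)=h(t)\un_{S(t)}\ge0.
\end{equation}
A reflected solution is \emph{flat} if it starts at an equilibrium. This means that $X(s)=sx^*$ on some interval $[0,t]$, $t>0$, where
\begin{equation}\label{eq:equil}
x^*=(\sigma Ux^*-\lambda^*)_+\qquad\text{for a constant }\lambda^*.
\end{equation}

The theorem will follow from four propositions.

\begin{prop}[Compactness]\label{prop:compact}
Every sequence $T\to\infty$ has a subsequence along which, on a suitable probability space, $(X^T,\Xi^T,\Lambda^T)$ converges to a reflected solution. The convergence is locally uniform in time, almost surely and in $L^2$.
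\end{prop}

We call such a limit a \emph{scaling limit}.

\begin{prop}[Turnover and May's bound]\label{prop:may}
Consider a reflected solution which is not flat.
\begin{enumerate}
\item For every regular $t$ there is $\delta(t)>0$ such that, for all regular times $t_1,\dots,t_j\in(t-\delta(t),t)$,
$$
\PP\{\ell(t_1)<0,\dots,\ell(t_j)<0,\ y(t)>0\}>0.
$$
\item $\PP(S(t))\le\sigma^{-2}$ for almost every $t$.
\end{enumerate}
\end{prop}

\begin{prop}[No equilibrium]\label{prop:flat}
If $\sigma>\sqrt2$, no scaling limit is flat.
\end{prop}

\begin{prop}[No fast fluctuations]\label{prop:strong}
If a scaling limit satisfies $\PP(S(t))\le\sigma^{-2}$ for almost every $t$, then, along a further subsequence, $y^T\to y$ in $L^2_{\rm loc}(\R_+;L^2)$ and $\lambda^T\to\lambda$ in $L^1_{\rm loc}$.
\end{prop}

The mechanism is as follows. Away from equilibrium, species keep returning, and each return adds a new direction to the span of the trajectory. A community above May's bound can accommodate only finitely many directions. The equilibrium itself is ruled out because it amplifies the trace left by its extinct species faster than time dilutes it. Finally, a community within May's bound damps all fluctuations that are faster than its age.

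\subsection{Compactness: proof of Proposition \ref{prop:compact}}

By Lemma \ref{lem:exist}, $\int_0^L\|y^T\|^2=\int_0^L\|\eta^T\|^2\le C(1+L)$. Also $|\lambda^T|\le(1+\sigma)\|y^T\|^2$. The laws of $(X^T,\Xi^T)$ are therefore tight in $C(\R_+)^2$, and Helly's theorem applies to the nonincreasing functions $\Lambda^T(t)-\mu_0t$. Along a subsequence, by Skorokhod's representation, $(X^T,\Xi^T)\to(X,\Xi)$ locally uniformly almost surely, and $\Lambda^T\to\Lambda$ pointwise.

The variables $\sup_{[0,L]}|\Xi^T|\le\int_0^L|\eta^T|$ are bounded in $L^4$. By \eqref{eq:scaled}, so are the variables $X^T(L)$. Hence the convergence of $(X^T,\Xi^T)$ also holds in $L^2$, and the first two properties of a reflected solution pass to the limit. Moreover $y^T$ and $\eta^T$ converge weakly in $L^2_{\rm loc}(\R_+;L^2)$ to the derivatives $y\ge0$ and $\eta$ of $X$ and $\Xi$.

It remains to show that $\Lambda$ has no singular part. The processes $\ell^T$ converge to $\ell=\sigma\Xi-\Lambda-X$ in $L^2$ at each time, and strongly in $L^2_{\rm loc}(\R_+;L^2)$. By \eqref{eq:scaled} and Jensen's inequality,
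$$
\E\,\ell^T(t)_+\le\kappa/T,\qquad\E[y^T(t)\ell^T(t)]\ge0.
$$
In the limit, $\ell(t)\le0$ for every $t$, and $\E[y(s)\ell(s)]=0$ for almost every $s$. For such $s$ and any $\delta>0$ we get $\E[y(s)(\ell(s+\delta)-\ell(s))]\le0$, and therefore
$$
\Lambda(s)-\Lambda(s+\delta)\le(1+\sigma)\,\|y(s)\|\int_s^{s+\delta}\|y\|.
$$
Dividing by $\delta$ and letting $\delta\to0$ gives $-(1+\sigma)\|y\|^2\le\Lambda'\le\mu_0$ in the sense of distributions on $(0,\infty)$. Furthermore $-t\le\Lambda(t)\le\mu_0t$, because $\E\ell(t)\le0$. Thus $\Lambda$ is locally absolutely continuous on $\R_+$. By monotonicity, $\Lambda^T\to\Lambda$ locally uniformly. Laplace's principle in \eqref{eq:scaled} now gives $X(t)=\max_{s\le t}H(s)$. \qed

\subsection{Turnover and May's bound: proof of Proposition \ref{prop:may}}

\subsubsection*{Proof of (1)}
For regular $t$, introduce the smallest backward slope
$$
\rho(t)=\inf_{0\le s<t}\frac{H(t)-H(s)}{t-s}.
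$$
Almost surely $-\infty<\rho(t)\le h(t)$, and $S(t)=\{\rho(t)\ge0\}$.

Suppose that $\rho(t)=h(t)$ almost surely. For $s<t$, the Gaussian variable $H(t)-H(s)-(t-s)h(t)$ is then nonnegative, so its variance vanishes. As $U$ is an isometry, $X(t)-X(s)=(t-s)y(t)$, and thus $X(s)=sy(t)$ on $[0,t]$. Also $y(t)=h(t)_+$ by \eqref{eq:compl}. The solution is flat, contrary to our assumption.

Hence $\PP\{\rho(t)<h(t)\}>0$. For some $\delta\in(0,t)$, the following event $G$ has positive probability: the slopes of $H$ over the intervals $[s,t]$ with $t-\delta\le s<t$ have an infimum larger than $\rho(t)$. On $G$, the infimum defining $\rho(t)$ is attained at some $s_0<t-\delta$. Let $t_i\in(t-\delta,t)$. The slope over $[s_0,t]$ is a strict convex combination of the slopes over $[s_0,t_i]$ and $[t_i,t]$, and the latter exceeds $\rho(t)$. So the former is smaller than $\rho(t)$. Therefore
\begin{equation}\label{eq:order}
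\PP\big\{\max_i\rho(t_i)<\rho(t)\big\}>0.
\end{equation}

Let $e$ be the orthogonal projection of the constant function $1$ on $\cH$. Then $\E[X(s)e]=s$, and in particular $e\ne0$. With $g=\sigma Ue/\|e\|^2$, Gaussian regression gives
$$
H(s)=sg+H^0(s),\qquad H^0\text{ independent of }g.
$$
Changing $g$ shifts all the slopes by the same amount, so the event in \eqref{eq:order} depends only on $H^0$. Since $g$ is a nondegenerate Gaussian variable, conditioning on $H^0$ shows that
$$
\PP\big\{\max_i\rho(t_i)<0<\rho(t)\big\}>0.
$$
On this event $\ell(t_i)<0$ for all $i$, and $y(t)=h(t)\ge\rho(t)>0$.

\subsubsection*{Proof of (2)}
Otherwise, for some $\eps>0$, there is an uncountable set $E$ of regular times with $\PP(S(t))\ge\sigma^{-2}+2\eps$. Fix an integer $N>9/\eps^2$. By separability, we may shrink $E$ so that it remains uncountable and $\PP(S(t)\triangle S(t'))\le\eps/N$ for all $t,t'\in E$. After removing countably many points, we may assume that $E\cap(t-\delta,t)$ is uncountable for all $t\in E$ and $\delta>0$.

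Choose successively $t_N>t_{N-1}>\dots>t_1$ in $E$, with $t_i>t_j-\delta(t_j)$ whenever $i<j$. By (1), for each $j$ there is an event of positive probability on which $y(t_j)>0$ and $y(t_i)=0$ for all $i<j$. Hence $y(t_1),\dots,y(t_N)$ are linearly independent. Let $w_1,\dots,w_N$ be an orthonormal basis of their span. The variables $Z_j=Uw_j$ are i.i.d.\ standard Gaussian.

The event $S=\bigcap_jS(t_j)$ has probability at least $\sigma^{-2}+\eps$. By \eqref{eq:compl}, there are constants $c_j$ such that $w_j=\sigma Z_j-c_j$ on $S$. Consequently
$$
1\ge\E\big[\un_S(\sigma Z_j-c_j)^2\big]\ge\sigma^2\Big(\E[\un_SZ_j^2]-\frac{\E[\un_SZ_j]^2}{\PP(S)}\Big).
$$
We average over $j$. The variable $N^{-1}\sum_j(Z_j^2-1)$ has $L^2$ norm $\sqrt{2/N}$, and $\sum_j\E[\un_SZ_j]^2\le\PP(S)$ by Bessel's inequality. We obtain
$$
\sigma^{-2}\ge\PP(S)-\sqrt{2/N}-1/N>\PP(S)-\eps,
$$
a contradiction. \qed

\begin{rem}
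A heuristic identity relating the returns of rare species to $1-\sigma^2\PP(S)$ appears in \cite[Eq.~(10)]{pb2}. It presupposes a stationary limit whose correlation function has a one-sided derivative at zero. The dimension count above requires no such regularity.
\end{rem}

\subsection{No equilibrium: proof of Proposition \ref{prop:flat}}

Suppose that a scaling limit along $(T_k)$ is flat. After multiplying $T_k$ by a constant, we may assume that it is flat on $[0,1]$.

\subsubsection*{The equilibrium violates May's bound}
By \eqref{eq:equil}, $x^*=\sigma\|x^*\|(Z+\Delta)_+$ with $Z\sim\mathcal N(0,1)$ and $\Delta\in\R$. Let $\phi=\PP\{x^*>0\}\in(0,1)$. Taking $L^2$ norms and integrating by parts, we find
$$
\sigma^{-2}=\E(Z+\Delta)_+^2=\phi+\Delta\,\E(Z+\Delta)_+.
$$
Since $\sigma^{-2}<1/2=\E Z_+^2$, we have $\Delta<0$, and so
\begin{equation}\label{eq:phi}
\sigma^2\phi>1.
\end{equation}
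This is the only place where $\sigma>\sqrt2$ is used. We can now choose $\theta\in(0,1)$ and $\gamma\in(0,\phi)$, and then $\beta,\eps>0$, such that
\begin{equation}\label{eq:constants}
\sigma\theta\gamma>\sqrt\phi,\qquad\PP\{(1-\theta)x^*\ge2\beta\}-(2\eps/\beta)^2>\gamma.
\end{equation}

\subsubsection*{A solution that stays near the equilibrium forever}
Let $p(t)=X^1(t)/t$ be the time average of the unscaled solution, and $p_k=p(T_k)$. The pair $(p_k,Up_k)$ converges in law to $(x^*,Ux^*)$, and the variables $p_k^2$ are uniformly integrable. For each $a\in(0,1)$, flatness gives
$$
\sup_{aT_k\le t\le T_k}\|p(t)-p_k\|\xrightarrow[k\to\infty]{}0.
$$
Let $T_k'$ be the smallest $t\in[1,T_k]$ such that $\|p-p_k\|\le\eps$ on $[t,T_k]$. Then $T_k/T_k'\to\infty$. Along a subsequence, one of two cases occurs.

\emph{Case A: $T_k'$ is bounded.} We take a limit in law of $(y_0,X^1,\Xi^1,p_k,Up_k)$.

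\emph{Case B: $T'_k\to\infty$.} Then $\|p(T_k')-p_k\|=\eps$. We take a scaling limit along $(T_k')$, jointly with $(p_k,Up_k)$.

In both cases, denote the limit by $(X,\Xi,x^*,\eta^*)$, and write $H=\sigma\Xi-\Lambda$, with $\Lambda=\Lambda^1$ in Case A. The family $(\Xi,\eta^*)$ is centered Gaussian, and it is independent of $y_0$ in Case A. By uniform integrability, $X(t)\mapsto\Xi(t)$ and $x^*\mapsto\eta^*$ define an isometry $U$ on the closed span $\cH'$ of $x^*$ and the $X(t)$. We have $\E x^*=1$, $x^*=(\sigma\eta^*-\lambda^*)_+$, and
\begin{equation}\label{eq:near}
\|X(t)-tx^*\|\le\eps t\qquad\text{for all large }t.
\end{equation}
In Case A, $X$ is given in terms of $H$ by \eqref{eq:logistic}. In Case B, it is the running maximum of $H$, and $\|X(1)-x^*\|=\eps$.

Let $S=\{x^*>0\}$. We shall prove that
\begin{equation}\label{eq:liouville}
X(t)=0\quad\text{almost surely on }S^c,\text{ for every }t.
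\end{equation}
This is absurd in Case A, where $X(t)>0$ for $t>0$. In Case B, it gives $H(1)\le0$ on $S^c=\{\sigma\eta^*\le\lambda^*\}$. Conditionally on $\eta^*$, the variable $H(1)$ is Gaussian with standard deviation $\sigma\,\mathrm{dist}(X(1),\R x^*)$. This distance must then vanish. Comparing means gives $X(1)=x^*$, which is again a contradiction.

\subsubsection*{Proof of \eqref{eq:liouville}}
Let $P$ be the orthogonal projection on $\cH'$, and define
$$
v_0=P\un_{S^c},\qquad v_{j+1}=P(\un_S\,Uv_j),\qquad a_j(t)=\E[X(t)v_j].
$$
We have $v_0\perp x^*$. If $v_j\perp x^*$, then $Uv_j$ is independent of $\eta^*$. It follows that $v_{j+1}\perp x^*$ and $\|v_{j+1}\|\le\sqrt\phi\,\|v_j\|$. So $\|v_j\|\le\phi^{j/2}$ for all $j$.

The derivative of $X(t)$ with respect to the path $H$ is a positive random measure $\pi_t$ on $[0,t]$. In Case A, it is $\pi_t(ds)=y_0e^{H(s)-X(t)}ds$. In Case B, it is the Dirac mass at the first maximizer of $H$ on $[0,t]$.

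The covariance of $H(s)$ and $Uv_j$ is $\sigma a_j(s)$. Regress $H$ on $Uv_j$. Given the residual process, $\eta^*$ and (in Case A) $y_0$, the event $S$ is fixed and $X(t)$ is a Lipschitz function of $Uv_j$. One-dimensional Gaussian integration by parts yields
\begin{equation}\label{eq:recursion}
a_{j+1}(t)=\E[\un_SX(t)\,Uv_j]=\sigma\,\E\Big[\un_S\int_{[0,t]}a_j\,d\pi_t\Big].
\end{equation}
The function $a_0(t)=\E[X(t)\un_{S^c}]$ is nonnegative and nondecreasing. By \eqref{eq:recursion}, every $a_j$ is nonnegative.

In Case A, $\pi_t((\theta t,t])=1-e^{X(\theta t)-X(t)}$. In Case B, this mass equals one whenever $X(t)>X(\theta t)$. By \eqref{eq:near} and Chebyshev's inequality, for large $t$,
$$
\PP\big(S\cap\{X(t)-X(\theta t)\ge\beta t\}\big)\ge\PP\{(1-\theta)x^*\ge2\beta\}-(2\eps/\beta)^2.
$$
By \eqref{eq:constants}, in both cases $\E[\un_S\,\pi_t((\theta t,t])]\ge\gamma$ for all large $t$. For any large $t_0$, \eqref{eq:recursion} then gives by induction
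$$
a_j(t)\ge(\sigma\gamma)^ja_0(t_0)\qquad\text{for all }t\ge\theta^{-j}t_0.
$$
On the other hand, $a_j(\theta^{-j}t_0)\le\|X(\theta^{-j}t_0)\|\,\|v_j\|\le Ct_0\theta^{-j}\phi^{j/2}$ by \eqref{eq:near}. Hence
$$
a_0(t_0)\le Ct_0\Big(\frac{\sqrt\phi}{\sigma\theta\gamma}\Big)^j\xrightarrow[j\to\infty]{}0.
$$
Since $t_0$ is arbitrarily large, $a_0$ vanishes identically. This is \eqref{eq:liouville}. \qed

\subsection{No fast fluctuations: proof of Proposition \ref{prop:strong}}

The event $S(t)=\bigcap_{s<t}\{H(t)\ge H(s)\}$ is convex in the Gaussian variables. We exploit this through the variance inequality of Brascamp and Lieb \cite{bl}, whose equality case we also need.

\begin{lemma}\label{lem:BL}
Let $S$ be an event of positive probability defined by countably many linear inequalities in a jointly Gaussian family containing $\zeta$. Then $\var(\zeta\mid S)\le\var(\zeta)$, and equality implies that $\zeta$ is independent of $S$.
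\end{lemma}

\begin{proof}
We may assume $\var(\zeta)>0$. Marginals of log-concave functions are log-concave \cite{prekopa}, so $f(z)=\PP(S\mid\zeta=z)$ is a decreasing limit of log-concave functions, and is log-concave. The law of $\zeta$ given $S$ thus has a log-concave density with respect to the Gaussian law of $\zeta$. By Caffarelli's contraction theorem \cite{caff}, it is the law of $F(\zeta)$ for a nondecreasing $1$-Lipschitz map $F$. With $\zeta'$ an independent copy of $\zeta$,
$$
2\var(\zeta\mid S)=\E(F(\zeta)-F(\zeta'))^2\le2\var(\zeta).
$$
Equality forces $F$ to be a translation, so $f(z)=Ce^{bz}$. As $f\le1$, we get $b=0$.
\end{proof}

\subsubsection*{An energy identity}
By a diagonal argument it suffices to work on $[0,L]$, with $L$ an integer. Let $\bar y^T$ and $\bar\eta^T$ be the averages of $y^T$ and $\eta^T$ over the dyadic intervals of length $\delta_T$. If $\delta_T\to0$ slowly enough, Proposition \ref{prop:compact} gives $\bar y^T\to y$ and $\bar\eta^T\to\eta$ in $L^2([0,L];L^2)$. Along a subsequence, $\bar y^T(t)\to y(t)$ in $L^2$ for almost every $t$. Put
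$$
w^T=y^T-\bar y^T,\qquad\zeta^T=\eta^T-\bar\eta^T,\qquad q^T(t)=\|w^T(t)\|^2-\sigma\E[w^T(t)\zeta^T(t)].
$$
The variable $\zeta^T(t)$ is centered, jointly Gaussian with $\Xi^T$, and has variance $\|w^T(t)\|^2$. Since $\E|w^T(t)|\le2$, \eqref{eq:basic} gives
\begin{equation}\label{eq:coercive}
q^T\ge\tfrac12\|w^T\|^2-C_\sigma.
\end{equation}
The processes $w^T$ and $\zeta^T$ integrate to zero over each dyadic interval. By the definition of $\lambda^T$,
$$
\int_0^Lq^T=-\Lambda^T(L)-\int_0^L\big(\|\bar y^T\|^2-\sigma\E[\bar y^T\bar\eta^T]\big).
$$
By \eqref{eq:compl}, $\|y\|^2=\E[yh]=\sigma\E[y\eta]-\lambda$ at regular times. Therefore
\begin{equation}\label{eq:energy}
\int_0^Lq^T\xrightarrow[T\to\infty]{}0.
\end{equation}

\subsubsection*{A pointwise estimate}
Fix a regular $t$ such that $\PP(S(t))\le\sigma^{-2}$ and $\bar y^T(t)\to y(t)$. We claim that
\begin{equation}\label{eq:claim}
w^T(t)\to0\text{ in }L^2\quad\text{along every subsequence on which }\limsup q^T(t)\le0.
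\end{equation}
Along such a subsequence, $\|w^T(t)\|$ is bounded by \eqref{eq:coercive}. Suppose that $\|w^T(t)\|^2\to v>0$ along a further subsequence. Take a joint limit in law $(X,\Xi,y^\sharp,\zeta)$ of $(X^T,\Xi^T,y^T(t),\zeta^T(t))$, and write $S=S(t)$ and $w=y^\sharp-y(t)$.

The variable $\zeta$ is centered with variance $v$, and jointly Gaussian with $H$. We have $y^\sharp\ge0$. Since $y^T(t)\le\kappa e^{T\ell^T(t)}$, the variable $y^\sharp$ vanishes outside $S$, and so does $w$. By Fatou's lemma, $\|w\|^2\le v$. The variables $w^T(t)$ and $w^T(t)\zeta^T(t)$ are uniformly integrable, so $\E w=0$ and $v\le\sigma\E[w\zeta]$. With $b=\E[\zeta\mid S]$, the Cauchy-Schwarz inequality and Lemma \ref{lem:BL} give
$$
v\le\sigma\E[w\,(\zeta-b)\un_S]\le\sigma\|w\|\sqrt{\PP(S)\var(\zeta\mid S)}\le v.
$$
All these inequalities are thus equalities. It follows that $\zeta$ is independent of $S$, that $b=0$, and that $w=c\zeta$ on $S$ for some $c>0$.

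On $S$, both $h(t)=y(t)$ and $h(t)+c\zeta=y^\sharp$ are nonnegative. So each of the Gaussian variables $h(t)$ and $h(t)+c\zeta$ is nonnegative with conditional probability at least $\PP(S)>0$ given $\zeta=z$, for almost every $z$. Letting $z\to\pm\infty$ shows that both are uncorrelated with $\zeta$. This is impossible since $cv>0$, and \eqref{eq:claim} is proved.

\subsubsection*{Conclusion}
Since $|q^T|\le(1+\sigma)\|w^T\|^2$, \eqref{eq:claim} implies that the negative part of $q^T(t)$ tends to zero for almost every $t$. This negative part is bounded by $C_\sigma$, so \eqref{eq:energy} yields $q^T\to0$ in $L^1([0,L])$. Along a subsequence, $q^T(t)\to0$ almost everywhere, and then $\|w^T(t)\|\to0$ almost everywhere by \eqref{eq:claim}. By \eqref{eq:coercive}, the functions $\|w^T\|^2$ are uniformly integrable on $[0,L]$. Hence $w^T$ and $\zeta^T$ tend to zero in $L^2([0,L];L^2)$. Thus $y^T\to y$, $\eta^T\to\eta$, and $\lambda^T=\sigma\E[y^T\eta^T]-\|y^T\|^2\to\lambda$ in $L^1([0,L])$. \qed

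\subsection{End of the proof of Theorem \ref{th:aging}}\label{sec:end}

Let $\sigma>\sqrt2$ and $\mu>\mu_0$. By the four propositions, every sequence $T\to\infty$ has a subsequence with a non-flat scaling limit, for which the conclusions of Propositions \ref{prop:may} and \ref{prop:strong} hold. We fix such a subsequence.

\subsubsection*{Back to the original clock}
Put $m^T(s)=m(Ts)$, $r^T=\mu-\lambda^T$ and $r=\mu-\lambda\ge r_-:=\mu-\mu_0>0$. Then $T^{-1}\dot m^T=1-r^Tm^T$. For a smooth function $\tilde r\ge r_-$, the difference $d=m^T-1/\tilde r$ satisfies
$$
T^{-1}\dot d=-\tilde r\,d+(\tilde r-r^T)m^T-T^{-1}(1/\tilde r)'.
$$
Hence $r_-\int_0^L|d|\le m_+\int_0^L|\tilde r-r^T|+O(1/T)$. Taking $\tilde r$ close to $r$ in $L^1$, we get $m^T\to1/r$ in $L^1_{\rm loc}$. Next,
$$
\Theta^T(s):=\frac{\Theta(Ts)}T=\int_0^s\frac1{m^T}=\int_0^sr^T+\frac1T\log\frac{m^T(s)}{m(0)}.
$$
Since $m^T\le m_+$, we have $\limsup\Theta^T(s)\le\Theta^\infty(s):=\int_0^sr$. By the lemmas of Fatou and Scheff\'e, $1/m^T\to r$ in $L^1_{\rm loc}$. So $\Theta^T\to\Theta^\infty$ and $T^{-1}\log m^T\to0$ locally uniformly. The map $\Theta^\infty$ is an absolutely continuous homeomorphism of $\R_+$ with Lipschitz inverse. It preserves null sets, and the inverses of the maps $\Theta^T$ converge locally uniformly to its inverse.

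Define $\hat x$ and $\hat\ell$ by $\hat x(\Theta^\infty(s))=y(s)/r(s)$ and $\hat\ell(\Theta^\infty(s))=\ell(s)$. We claim that
\begin{equation}\label{eq:final}
x(T\,\cdot)\to\hat x\ \text{ in }L^1_{\rm loc}(\R_+;L^1),\qquad T^{-1}\log x(T\,\cdot)\to\hat\ell\ \text{ locally uniformly, almost surely}.
\end{equation}
The second convergence follows from \eqref{eq:clock} and \eqref{eq:scaled}. For the first, let $F:\R_+\to L^1$ be continuous. Changing variables,
$$
\int_0^{\Theta^T(L)}\big\|x(Tt)-F\big((\Theta^T)^{-1}(t)\big)\big\|_1dt=\int_0^L\Big\|y^T-\frac F{m^T}\Big\|_1ds\ \longrightarrow\ \int_0^L\|y-rF\|_1\,ds.
$$
The limit equals $\int_0^{\Theta^\infty(L)}\|\hat x-F\circ(\Theta^\infty)^{-1}\|_1dt$, and it can be made arbitrarily small by the choice of $F$. As $F\circ(\Theta^T)^{-1}\to F\circ(\Theta^\infty)^{-1}$ locally uniformly, the claim follows. Passing to a subsequence, we may also assume that $x(Tt)\to\hat x(t)$ in $L^1$ for almost every $t$.

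\subsubsection*{The four statements}
If one of the statements failed, it would fail along a sequence $T\to\infty$. We may then assume that \eqref{eq:final} holds along this sequence.

(1) The quantity of interest is $\int_0^1\|x(T(t+u_T/T))-x(Tt)\|_1dt$. It tends to zero by \eqref{eq:final} and the continuity of translations in $L^1$.

(2) By Proposition \ref{prop:may}(1), we can choose $1<s<t<1+\delta$, outside any given null set, such that
\begin{equation}\label{eq:return}
\PP\{\hat\ell(s)<0,\ \hat x(t)>0\}>0.
\end{equation}
If (2) failed, there would be $c_T\to0$ with $\PP\{x(Ts)<e^{-c_TT},\ x(Tt)>c_T\}\le c_T$ along our sequence. By \eqref{eq:final}, the lower limit of these probabilities is at least the probability in \eqref{eq:return}, a contradiction.

(3) If (3) failed, then $t^{-1}\int_0^t\hat x$ would be constant on $[1,1+\delta]$. So $\hat x(t)$ would be the same random variable for almost every $t$ in this interval. This contradicts \eqref{eq:return}, because $\hat x(s)=0$ on $\{\hat\ell(s)<0\}$.

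(4) By \eqref{eq:final} and Proposition \ref{prop:may}(2), for almost every $t$,
$$
\limsup_T\PP\{x(Tt)\ge e^{-u_T}\}\le\PP\{\hat\ell(t)=0\}\le\sigma^{-2}.
$$
Dominated convergence on $[0,1]$ concludes the proof. \qed

\section{Replicator dynamics and open questions}\label{sec:remarks}

\subsection{Arbitrary mean interaction}
The equation for $\y_n$ in \eqref{eq:rep} is the random replicator equation of \cite{od}, with independent entries. It does not contain $\mu$, and neither do Propositions \ref{prop:conv} and \ref{prop:compact}--\ref{prop:strong}. The last part of Section \ref{sec:end} applies directly to $y^T$, without any change of time. We have therefore also proved the following.

\begin{theo}[Aging, replicator case]
For every $\sigma>\sqrt2$, statements (1)--(4) of Theorem \ref{th:aging} hold with $x$ replaced by the solution of \eqref{eq:mf}.
\end{theo}

By \eqref{eq:clockn}, this describes the relative abundances $x_k/\la\x_n\ra$ in \eqref{eq:LV} for every real $\mu$, when time is measured by the cumulated biomass $\int\la\x_n\ra\,dt$.

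\subsection{What is not proved}
The limit $n\to\infty$ is taken first, so our results say nothing about $t\to\infty$ at fixed $n$. Statements (1) and (4) hold on average over time, and we have not excluded a sparse set of exceptional times.

The physics literature predicts more \cite{pb1,pb2}: the scaling limit should be unique and stationary in $\log t$, and the inequality in May's bound should be strict. These points remain open. So do the cases of correlated pairs $(A_{k\ell},A_{\ell k})$ and of a small immigration rate. Correlations add a memory term to the mean-field equation. Immigration adds a second reflecting wall, and our proof of the convexity of $S(t)$ no longer applies.

\end{document}
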